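\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\tnorm}[1]{\lVert #1 \rVert_{\mathrm{tr}}}
\newcommand{\ipr}[1]{\langle #1\rangle}
\newcommand{\co}{\colon}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\Ave}{Ave}

\title{On Euclidean subspaces of weak Hilbert spaces\\ and the Johnson--Lindenstrauss lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

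\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\eps>0$, each $n$-dimensional subspace of a weak Hilbert space contains a uniformly Euclidean subspace of codimension at most $n^\eps$, and that no codimension $n^{o(1)}$ suffices in general. This settles a problem of Johnson and Naor from 2008. We also lower Pisier's bound $O(\log n)$ for the Euclidean distance of the whole subspace to $O((\log\log n)^\alpha)$, where $\alpha<1$ depends on the space, and show that exponents arbitrarily close to $1$ are needed. In particular, there are weak Hilbert spaces that fail the Johnson--Lindenstrauss lemma.
\end{abstract}

\section{Introduction}

Weak Hilbert spaces were introduced by Pisier~\cite{Pis88,Pis89}, following his work with Milman~\cite{MP}. They are the Banach spaces in which every finite-dimensional subspace contains a subspace of proportional dimension that is uniformly Euclidean and uniformly complemented. Equivalently, they are the spaces in which Hadamard's inequality for $n\times n$ determinants holds up to a factor~$C^n$. The class is closed under subspaces, quotients and duals, and its members are superreflexive and have the approximation property.

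Nevertheless, such a space can differ considerably from a Hilbert space. The $2$-convexified Tsirelson space contains no copy of $\ell_2$, see~\cite{Joh76} and~\cite[Chapter~13]{Pis89}, and there are examples without an unconditional basis~\cite{Kom} or with few symmetries~\cite{ABR}.

It is therefore natural to ask how large the difference can be in a given dimension. Let $D_n(X)$ be the largest Banach--Mazur distance of an $n$-dimensional subspace of $X$ to Euclidean space. In 1988, Pisier~\cite[Corollary~2.5]{Pis88} proved
\begin{equation}\label{eq:pisier}
D_n(X)\;\le\; C\,\log(n+1)
\end{equation}
for every weak Hilbert space $X$, and we know of no better general bound in the literature.

A finer question was raised by Johnson and Naor~\cite{JN}. They call $X$ \emph{$h$-Hilbertian} if every $n$-dimensional subspace contains a subspace of codimension $O(h(n))$ whose distance to Euclidean space is $O(1)$. They showed that $\log$-Hilbertian spaces satisfy the \emph{Johnson--Lindenstrauss lemma}, that is, any $n$ points can be mapped linearly, with bounded distortion, into a subspace of dimension $O(\log n)$. They left open whether every weak Hilbert space is $\log$-Hilbertian, or at least $h$-Hilbertian for some $h(n)=o(n)$, and whether every weak Hilbert space satisfies the Johnson--Lindenstrauss lemma. The last question is repeated in~\cite{Sua}.

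Positive answers are known under additional assumptions. It follows from work of Nielsen and Tomczak-Jaegermann~\cite{NT} that weak Hilbert spaces with an unconditional basis are $h$-Hilbertian for a function $h$ that grows more slowly than every iterated logarithm, see~\cite{JN}. Su\'arez de la Fuente~\cite{Sua} showed that a certain twisted Hilbert space, which is weak Hilbert and has no unconditional basis, is $\log$-Hilbertian. For arbitrary weak Hilbert spaces there is a qualitative theorem of Johnson: for each $n$, the $n$-dimensional subspaces of a suitable finite-codimensional subspace are uniformly Euclidean, see~\cite[Chapter~14]{Pis89}.

In Theorem~\ref{thm:main}, we show that for every weak Hilbert space $X$ there are $C\ge1$ and $\alpha<1$ such that, for each $k\ge2$, some subspace $Y\subseteq X$ of codimension at most $k$ satisfies
\begin{equation}\label{eq:intro}
D_n(Y)\;\le\; C\,\Bigl(1+\log\frac{\log n}{\log k}\Bigr)^{\alpha}
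\qquad\text{for all } n\ge k.
\end{equation}
Thus $X$ is $n^\eps$-Hilbertian for every $\eps>0$, and~\eqref{eq:pisier} improves to
\[
D_n(X)\;=\;O\bigl((\log\log n)^\alpha\bigr).
\]

\medskip

The starting point of the proof is the method that Ullrich~\cite{Ull} used to compare s-numbers. One maximizes a determinant $\det(BSA)$ and borders it by one row and one column. The quotient of consecutive maxima then controls the error of the explicit approximation $SA(BSA)^{-1}BS$ of $S$. In Section~\ref{sec:delta}, we carry this out with prescribed vectors and functionals, and obtain bounded projections that remove any given directions. Once the dominant directions of a family of vectors are removed, the family satisfies a type~$2$ inequality (Proposition~\ref{prop:gauss}). This is the main new step, and it leads to~\eqref{eq:intro}.

\medskip

The rate in~\eqref{eq:intro} is the correct one. For every $\alpha<1$, we construct a weak Hilbert space that obeys the reverse inequality for all $n\ge k\ge2$, even if the $k$ discarded directions may depend on the $n$-dimensional subspace, see Theorem~\ref{thm:example}. These spaces are not $\log$-Hilbertian and fail the Johnson--Lindenstrauss lemma. The two theorems together determine all functions $h$ for which every weak Hilbert space is $h$-Hilbertian, see Corollary~\ref{cor:JN}.

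\section{Setting and main result}\label{sec:setting}

All spaces are real, all operators are bounded and linear, and $\log$ has base~$2$. For a Banach space $X\ne\{0\}$, we denote the closed unit ball by $B_X$, the dual by $X'$ and the duality by $\ipr{x,b}$. The dual of an operator $T$ is $T'$, and $I$ is the identity. For a finite-dimensional space $E$, let $d(E)$ be the least $\delta\ge1$ such that $E$ carries a Euclidean norm with $\norm{x}\le|x|\le\delta\norm{x}$. John's theorem gives $d(E)\le\sqrt{\dim E}$ for $E\ne\{0\}$.

An operator $A\co\ell_2^N\to X$ is given by its \emph{columns} $x_j=Ae_j\in X$, and an operator $B\co X\to\ell_2^N$ by its \emph{rows} $b_i=B'e_i\in X'$. Then $BA$ is the matrix $(\ipr{x_j,b_i})_{i,j}$. We put
\[
[A]\,:=\,\Bigl(\sum_{j}\norm{x_j}^2\Bigr)^{1/2}
\qquad\text{and}\qquad
[B]\,:=\,\Bigl(\sum_{i}\norm{b_i}^2\Bigr)^{1/2},
\]
so that $\norm{A}\le[A]$ and $\norm{B}\le[B]$. The singular values of a matrix $T$ are $\sigma_0(T)\ge\sigma_1(T)\ge\dots$, continued by zeros, and their sum is the trace norm $\tnorm{T}$. We often use that $\sigma_{j+r}(T+R)\le\sigma_j(T)$ if $R$ has rank at most $r$. The trace norm of a product is at most the product of the Hilbert--Schmidt norms, and hence
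\begin{equation}\label{eq:easy}
\tnorm{BA}\;\le\; d(E)\,[A]\,[B]
\qquad\text{if } \ran A\subseteq E.
\end{equation}

The space $X$ is a \emph{weak Hilbert space} if there are $\delta>0$ and $C\ge1$ such that every finite-dimensional $E\subseteq X$ contains a subspace $F$ with $\dim F\ge\delta\dim E$ and $d(F)\le C$ that is the range of a projection on $X$ of norm at most $C$. By a theorem of Pisier, see~\cite{Pis88} or~\cite[Chapter~15]{Pis89}, this holds if and only if
\[
\Gamma(X)\,:=\,\sup\Bigl\{\bigl|\det(\ipr{x_j,b_i})_{i,j=1}^n\bigr|^{1/n}\co\; n\in\N,\ x_j\in B_X,\ b_i\in B_{X'}\Bigr\}
\]
is finite. We work only with this characterization. Clearly, $\Gamma(X)\ge1$. The constant does not increase when we pass to a subspace or to the dual, by the theorems of Hahn--Banach and Goldstine.

The quantities to be estimated are
\begin{align*}
D_n(X)&\,:=\,\sup_{\dim E\le n} d(E),\\[2pt]
D_{n,k}(X)&\,:=\,\sup_{\dim E\le n}\ \inf\bigl\{d(F)\co F\subseteq E,\ \dim(E/F)\le k\bigr\},
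\end{align*}
where $E$ runs through the subspaces of $X$. If $\dim X\ge n$, it suffices to take $\dim E=n$. For $2\le k\le n$, we abbreviate
\[
\Lambda(n,k)\,:=\,1+\log\log n-\log\log k .
\]

\begin{theorem}\label{thm:main}
Let $X$ be a weak Hilbert space. There are $C\ge1$ and $\alpha\in(0,1)$, depending only on $\Gamma(X)$, with the following property. For every $k\ge2$, there is a closed subspace $Y\subseteq X$ of codimension at most $k$ such that
\[
D_{n,k}(X)\;\le\; D_n(Y)\;\le\; C\,\Lambda(n,k)^\alpha
\qquad\text{for all } n\ge k.
\]
Moreover,
\[
D_n(X)\;\le\; C\,(1+\log\log n)^\alpha
\qquad\text{for all } n\ge2.
\]
\end{theorem}

The first inequality is immediate, since one can take $F=E\cap Y$. For $k=\lceil n^\eps\rceil$ with $0<\eps\le1$, the theorem provides subspaces of distance at most $C(1+\log(1/\eps))^\alpha$ to Euclidean space. Theorem~\ref{thm:example} shows that no fixed $\alpha<1$ works for all weak Hilbert spaces, in either of the two bounds.

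\medskip

In Sections~\ref{sec:delta}--\ref{sec:proof}, we fix $\Gamma\ge1$, put
\[
K\,:=\,3\,\Gamma^2,
\]
and let $X$ be any Banach space with $\Gamma(X)\le\Gamma$. The results of these sections thus apply to $X'$ and to subspaces of $X$ with the same constants.

\section{A relative determinant quantity}\label{sec:delta}

We first recall the bordering step from the proof of~\cite[Lemma~3]{Ull}. Let $S\co V\to X$ be an operator, and let $A\co\ell_2^k\to V$ and $B\co X\to\ell_2^k$ be such that $BSA$ is invertible. Form $A_0$ and $B_0$ by appending a column $x\in V$ and a row $b\in X'$. Schur's determinant formula gives
\begin{equation}\label{eq:border}
\det(B_0SA_0)=\det(BSA)\,\ipr{(S-L)x,b},
\quad\text{where } L:=SA(BSA)^{-1}BS.
\end{equation}
For $k=0$, the empty determinant is $1$ and $L=0$. If $S=I$, then $L$ is the projection $P=A(BA)^{-1}B$, which satisfies $PA=A$ and $BP=B$.

Let $E\subseteq X$ and $F\subseteq X'$ be finite-dimensional. We define
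\[
\Delta_k(E,F)\,:=\,\sup\bigl|\det(\ipr{x_j,b_i})_{i,j=1}^k\bigr|,
\]
where the supremum is over all $x_1,\dots,x_k\in B_X$ and $b_1,\dots,b_k\in B_{X'}$ with $E\subseteq\spn\{x_j\}$ and $F\subseteq\spn\{b_i\}$. It is zero if there is no such system. Note that $\Delta_k(E,F)\le\Gamma^k$.

We say that a projection $P$ on $X$ \emph{fixes $E$ and $F$} if $Px=x$ for all $x\in E$ and $P'b=b$ for all $b\in F$. In this case, every $b\in F$ vanishes on $\ker P$. The role of the approximation numbers is played by
\[
a_k(E,F):=\inf\bigl\{\norm{I-P}\co P \text{ is a projection of rank} \le k \text{ fixing } E \text{ and } F\bigr\}.
\]
The first lemma bounds these numbers by quotients of consecutive determinants.

\begin{lemma}\label{lem:ratio}
If $\Delta_k(E,F)>0$, then
\[
\Delta_{k+1}(E,F)\;\ge\; a_k(E,F)\,\Delta_k(E,F).
\]
\end{lemma}

\begin{proof}
Let $(A,B)$ be a system as in the definition of $\Delta_k(E,F)$ with $\det(BA)\ne0$. The projection $P=A(BA)^{-1}B$ has rank $k$ and fixes $E$ and $F$. Appending any $x\in B_X$ and $b\in B_{X'}$ gives a system for $\Delta_{k+1}(E,F)$. By~\eqref{eq:border},
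\[
\Delta_{k+1}(E,F)\,\ge\,|\det(BA)|\,\norm{I-P}\,\ge\,|\det(BA)|\;a_k(E,F),
\]
and we maximize over $(A,B)$.
\end{proof}

Since the determinants grow at most exponentially, one of the first few quotients has to be small.

\begin{lemma}\label{lem:proj}
There is a projection $P$ of rank at most $2(\dim E+\dim F)$ that fixes $E$ and $F$ and satisfies $\norm{I-P}\le K$.
\end{lemma}

\begin{proof}
Let $n:=\dim E+\dim F$. If $n=0$, take $P=0$. Otherwise, we start from the empty system $(A,B)$ and enlarge it as long as $P=A(BA)^{-1}B$ does not fix $E$ and $F$.

If $Py\ne y$ for some $y\in E$, we append $x=(I-P)y/\norm{(I-P)y}$ and a norming functional $b$ of $x$. If instead $P'f\ne f$ for some $f\in F$, we append $b=(I-P')f/\norm{(I-P')f}$ and some $x\in B_X$ with $\ipr{x,b}\ge\frac12$. In both cases $\ipr{(I-P)x,b}=\ipr{x,b}\ge\frac12$, and the number $\dim(E\cap\ran A)+\dim(F\cap\ran B')$ increases. So the process stops after $m\le n$ steps, and~\eqref{eq:border} yields $\Delta_m(E,F)\ge2^{-n}$.

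Put $a:=a_{2n}(E,F)$, so that $a_k(E,F)\ge a$ for $k\le2n$. If $a>0$, then $n$ applications of Lemma~\ref{lem:ratio} give
\[
2^{-n}a^n\;\le\;\Delta_{m+n}(E,F)\;\le\;\Gamma^{2n}.
\]
In any case, $a\le2\Gamma^2<K$.
\end{proof}

For operators on a Hilbert space, we keep the columns orthonormal, as in~\cite[Section~4]{Ull}.

\begin{lemma}\label{lem:hilbert}
For every $S\co\ell_2^N\to X$ and $k\in\N_0$, there is an orthogonal projection $Q$ on $\ell_2^N$ of rank at most $k$ with
\[
\norm{S(I-Q)}\;\le\;\Gamma\,\sqrt{\frac{e}{k+1}}\;[S].
\]
\end{lemma}

\begin{proof}
Let $a$ be the minimum of $\norm{S(I-Q)}$ over all such $Q$, and assume $a>0$. Suppose that $j\le k$ and $|\det(BSU)|\ge a^j$, where $U\co\ell_2^j\to\ell_2^N$ is an isometry and $B$ has $j$ rows in $B_{X'}$. Put $L:=SU(BSU)^{-1}BS$. If $Q$ projects orthogonally onto $(\ker L)^\perp$, then $S(I-Q)=(S-L)(I-Q)$, and so $\norm{S-L}\ge a$. As $(S-L)U=0$, this norm is attained at a unit vector orthogonal to $\ran U$. By~\eqref{eq:border}, we can therefore pass from $j$ to $j+1$.

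Starting from $j=0$, we arrive at $|\det(BSU)|\ge a^r$ for $r:=k+1$. The squares of the $r\times r$ minors of $U$ add up to $1$. The Cauchy--Binet formula and the Cauchy--Schwarz inequality show that $\det(BSU)^2$ is at most the sum of the squared $r\times r$ minors of $BS$. Hence,
\[
a^{2r}\,\le\,\Gamma^{2r}\sum_{|J|=r}\prod_{j\in J}\norm{Se_j}^2
\,\le\,\frac{\Gamma^{2r}\,[S]^{2r}}{r!}
\,\le\,\Bigl(\frac{e\,\Gamma^2\,[S]^2}{r}\Bigr)^{r}. \qedhere
\]
\end{proof}

\begin{remark}[Earlier forms of these lemmas]
The estimate of Lemma~\ref{lem:hilbert} is a standard property of weak Hilbert spaces, see~\cite{Pis88,Pis89}. Johnson and Pisier~\cite{JP} found uniformly bounded operators of proportional rank that are the identity on a given subspace. According to~\cite{Tas}, Maurey showed in unpublished work that one can take projections, see also~\cite{Mas}. We do not claim the conclusions of this section as new. The proofs above give the form with both $E$ and $F$ that we need.
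\end{remark}

\section{Sums of independent vectors}\label{sec:sums}

A weak Hilbert space need not have type~$2$. We now show that the type~$2$ inequality does hold for a family of vectors whose operator norm is polynomially small. The first step is to modify arbitrary vectors so that their sums over random subsets are short. We write $\Ave_J$ for the average over all $J\subseteq\{1,\dots,M\}$ with $|J|=m$.

\begin{lemma}\label{lem:modify}
Let $x_1,\dots,x_M\in X$, $1\le m\le M$ and $\rho:=(\frac1M\sum_i\norm{x_i}^4)^{1/4}$. There are real numbers $t_{ij}$ with $t_{ii}=0$ and $\sum_jt_{ij}^2\le1$ for all $i$ such that the vectors $y_i:=x_i+\sum_jt_{ij}x_j$ satisfy
\[
\Ave_J\,\Bigl\|\sum_{i\in J}y_i\Bigr\|\;\le\;42\,\Gamma\rho\,\sqrt m .
\]
\end{lemma}

\begin{proof}
Let $R_0:=\{1,\dots,M\}$. Given a set $R_l\subseteq R_0$ with $M_l\ge1$ elements, let $A_l\co\ell_2(R_l)\to X$ have the columns $x_i$, $i\in R_l$. Then $[A_l]\le\rho(MM_l)^{1/4}$ by the Cauchy--Schwarz inequality. Lemma~\ref{lem:hilbert} with $k=\lfloor M_l/4\rfloor$ gives an orthogonal projection $Q_l$ with
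\[
\tr Q_l\le M_l/4
\qquad\text{and}\qquad
\norm{A_l(I-Q_l)}\le2\sqrt e\,\Gamma\rho\,(M/M_l)^{1/4}.
\]
Let $q_i$ be the diagonal entries of $Q_l$, and put $R_{l+1}:=\{i\in R_l\co q_i>\frac12\}$. Then $M_{l+1}\le M_l/2$, so the sets eventually become empty.

For $i\in R_l\setminus R_{l+1}$, the vector $v_i:=(I-Q_l)e_i/(1-q_i)$ has $i$-th coordinate~$1$ and squared length $1/(1-q_i)\le2$. Thus $y_i:=A_lv_i$ has the required form. Moreover,
\[
\Bigl\|\sum_{i\in J\cap(R_l\setminus R_{l+1})}y_i\Bigr\|
\;\le\;2\,\norm{A_l(I-Q_l)}\;|J\cap R_l|^{1/2}.
\]
Since $\Ave_J|J\cap R_l|^{1/2}\le(mM_l/M)^{1/2}$ and $M_l/M\le2^{-l}$, summation over $l$ gives the bound $4\sqrt e\,\Gamma\rho\sqrt m\,\sum_{l\ge0}2^{-l/4}\le42\,\Gamma\rho\sqrt m$.
\end{proof}

For a random vector $Z$ with values in a finite-dimensional subspace of $X$, we write
\[
\norm{Z}_{L_4}:=\bigl(\EE\norm{Z}^4\bigr)^{1/4}
\qquad\text{and}\qquad
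w(Z):=\sup_{b\in B_{X'}}\bigl(\EE\ipr{Z,b}^2\bigr)^{1/2}.
\]
We apply Lemma~\ref{lem:modify} to a large sample of $Z$. A functional that norms the sum of a few sample points is independent of all the others, and so it is hardly affected by the modification.

\begin{lemma}\label{lem:sum}
Let $Z_1,\dots,Z_m$ be independent copies of $Z$, where $\norm{Z}_{L_4}<\infty$. Then
\[
\Bigl\|\frac1{\sqrt m}\sum_{i=1}^mZ_i\Bigr\|_{L_4}\;\le\;46\,\Gamma\,\norm{Z}_{L_4}+m^2\,w(Z).
\]
\end{lemma}

\begin{proof}
Take $M:=m^3$ independent copies $Z_1,\dots,Z_M$. On a finite-dimensional space containing their values, fix a Borel selection of norming functionals, for instance the lexicographically smallest. For $|J|=m$, let $b_J$ be the functional selected for $\sum_{i\in J}Z_i$. For each outcome, let $\rho$, $t_{ij}$ and $y_i$ be given by Lemma~\ref{lem:modify} with $x_i=Z_i$. Evaluating $b_J$ at $\sum_{i\in J}y_i$, we find
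\[
\Bigl\|\sum_{i\in J}Z_i\Bigr\|
\,\le\,\Bigl\|\sum_{i\in J}y_i\Bigr\|
+\sum_{i,j\in J}|t_{ij}|\,\norm{Z_j}
+m\,\Bigl(\sum_{j\notin J}\ipr{Z_j,b_J}^2\Bigr)^{1/2}.
\]
Two distinct indices lie in $J$ with probability at most $m^2/M^2$, and we have $\sum_j|t_{ij}|\norm{Z_j}\le\sqrt M\rho$ for each $i$. As $t_{ii}=0$, the average of the middle term is at most $m^2\rho/\sqrt M=\rho\sqrt m$. Hence,
\[
\Ave_J\,\Bigl\|\sum_{i\in J}Z_i\Bigr\|
\;\le\;43\,\Gamma\rho\sqrt m+m\,\Ave_J\,\Bigl(\sum_{j\notin J}\ipr{Z_j,b_J}^2\Bigr)^{1/2}.
\]
We now take expectations. We have $\EE\rho\le\norm{Z}_{L_4}$, and $\EE\ipr{Z_j,b_J}^2\le w(Z)^2$ for $j\notin J$ by independence. With $f:=\norm{Z_1+\dots+Z_m}$ and $u:=\sqrt m\,\norm{Z}_{L_4}$, this shows
\begin{equation}\label{eq:mean}
\EE f\;\le\;43\,\Gamma u+m^{5/2}\,w(Z).
\end{equation}

To pass to $v:=(\EE f^4)^{1/4}$, we use the Efron--Stein inequality~\cite[Theorem~3.1]{BLM}. It states that $\Var G\le\sum_i\EE(G-G_i)^2$ for square-integrable functions $G,G_i$ of independent variables, provided that $G_i$ does not depend on the $i$-th variable. Let $f_i$ be the norm of the sum with $Z_i$ omitted. Then $|f-f_i|\le\norm{Z_i}$ and $|f^2-f_i^2|\le\norm{Z_i}(2f+\norm{Z_i})$. Therefore $\Var f\le u^2$ and $\Var(f^2)\le u^2(2v+u)^2$, and
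\[
v^2\,\le\,\EE f^2+\Var(f^2)^{1/2}\,\le\,(\EE f)^2+2u^2+2uv .
\]
So $(v-u)^2\le(\EE f)^2+3u^2$, which gives $v\le\EE f+3u$. Together with~\eqref{eq:mean}, this is the claim.
\end{proof}

Normalized sums of a centered vector $Z$ have the same value of $w$ as $Z$, so the lemma can be iterated. For $A\co\ell_2^N\to X$ and a standard Gaussian vector $g$ in $\R^N$, let $\ell(A):=(\EE\norm{Ag}^2)^{1/2}$.

\begin{proposition}\label{prop:gauss}
Let $A\co\ell_2^N\to X$, and let $m,s\in\N$ satisfy $m^s\ge2N$. Then
\[
\ell(A)\;\le\;3\,(46\,\Gamma)^s\,\bigl([A]+m^2\norm{A}\bigr).
\]
\end{proposition}

\begin{proof}
We normalize $[A]=1$ and put $x_i:=Ae_i$ and $\pi_i:=\frac12(\norm{x_i}^2+\frac1N)$. Choose an index $i$ with probability $\pi_i$ and, independently, a standard Gaussian number $\gamma$. The vector $Z:=\gamma x_i/\sqrt{\pi_i}$ is centered, with $w(Z)=\norm{A}$ and $\norm{Z}_{L_4}\le3^{1/4}\sqrt2\le2$.

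Let $Z^{(r)}$ be the sum of $m^r$ independent copies of $Z$, divided by $m^{r/2}$. By Lemma~\ref{lem:sum}, the number $\norm{Z^{(r)}}_{L_4}+m^2\norm{A}$ grows at most by the factor $46\,\Gamma$ when $r$ increases by one. Thus,
\begin{equation}\label{eq:iterated}
\norm{Z^{(s)}}_{L_4}\;\le\;(46\,\Gamma)^s\,\bigl(2+m^2\norm{A}\bigr).
\end{equation}

Let $\nu_i$ count how often the index $i$ occurs among the $m^s$ copies. This is a binomial variable with mean $\mu_i=m^s\pi_i\ge1$, so that $\EE\nu_i^2\le2\mu_i^2$. H\"older's inequality $\mu_i\le(\EE\nu_i^{1/2})^{2/3}(\EE\nu_i^2)^{1/3}$ gives $c_i:=\EE(\nu_i/\mu_i)^{1/2}\ge2^{-1/2}$. Now $Z^{(s)}$ has the distribution of $\sum_i(\nu_i/\mu_i)^{1/2}g_ix_i$, with $g$ independent of the $\nu_i$. By Jensen's inequality in the $\nu_i$ and the contraction principle,
\[
\EE\norm{Z^{(s)}}^2\;\ge\;\EE\Bigl\|\sum_ic_ig_ix_i\Bigr\|^2\;\ge\;\tfrac12\,\ell(A)^2 .
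\]
Combining this with~\eqref{eq:iterated} and $2\sqrt2\le3$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first combine the two preceding sections into a bound for singular values.

\begin{lemma}\label{lem:tail}
For every $r\in\N$, there is a constant $C_r$, depending only on $r$ and~$\Gamma$, such that
\[
\sum_{j\ge4k}\sigma_j(BA)\;\le\;C_r\,[A]\,[B]
\]
whenever $k\ge2$, $N\le k^r$, $A\co\ell_2^N\to X$ and $B\co X\to\ell_2^N$.
\end{lemma}

\begin{proof}
Let $[A]=[B]=1$. Lemma~\ref{lem:hilbert}, applied in $X$ and in $X'$, gives orthogonal projections $Q_1,Q_2$ of rank at most $k$ such that $A(I-Q_1)$ and $B'(I-Q_2)$ have norm at most $\Gamma\sqrt{e/k}$. Let $P$ be the projection of Lemma~\ref{lem:proj} that fixes $\ran(AQ_1)$ and $\ran(B'Q_2)$. Its rank is at most $4k$.

Put $A_1:=(I-P)A$ and $B_1:=B(I-P)$. Then $A_1=(I-P)A(I-Q_1)$, so that $[A_1]\le K$ and $\norm{A_1}\le K\Gamma\sqrt{e/k}$. The same bounds hold for $B_1'$. We apply Proposition~\ref{prop:gauss} with $m:=\lceil k^{1/4}\rceil$ and $s:=4(r+1)$. Since $m^s\ge k^{r+1}\ge2N$ and $m^2\le4\sqrt k$, we get
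\[
\ell(A_1),\ \ell(B_1')\;\le\;3\,(46\,\Gamma)^s\,K\,(1+4\sqrt e\,\Gamma)\;=:\;\sqrt{C_r}.
\]
For a suitable orthogonal matrix $U$,
\[
\tnorm{B_1A_1}=\tr(U^\top B_1A_1)=\EE\ipr{A_1g,B_1'Ug}\le\ell(A_1)\,\ell(B_1')\le C_r .
\]
The lemma follows because $BA-B_1A_1=BPA$ has rank at most $4k$.
\end{proof}

The discarded directions still depend on $A$ and $B$. We now choose them once and for all. To return to distances, we use the following criterion of Lindenstrauss and Pe{\l}czy\'nski~\cite{LP}, see also~\cite[Theorem~2.4]{Pis86}: \emph{if $E$ is finite-dimensional and $[AU]\le\kappa[A]$ for all $N$, all $A\co\ell_2^N\to E$ and all orthogonal $N\times N$ matrices $U$, then $d(E)\le\kappa$.}

\begin{proposition}\label{prop:poly}
There is a constant $\kappa$, depending only on $\Gamma$, with the following property. For every $n\ge64$, there is a subspace $G_n\subseteq X'$ of dimension at most $n$ such that $d(E)\le\kappa$ whenever $E\subseteq X$ is annihilated by $G_n$ and $\dim E\le n^3$.
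\end{proposition}

\begin{proof}
Let $k:=\lfloor\sqrt n/4\rfloor\ge2$, so that $16k^2\le n\le36k^2\le k^8$. Put $N:=k^{49}\ge n^6+1$ and $\kappa:=K^2(2C_{50}+4)$. We claim that some projection $P$ of rank at most $16k^2$ satisfies
\begin{equation}\label{eq:claim}
\tnorm{B(I-P)A}\le\kappa\,[A]\,[B]
\quad\text{for all } A\co\ell_2^N\to X,\ B\co X\to\ell_2^N.
\end{equation}

Suppose not. For $t=1,\dots,k$, we construct $A_t\co\ell_2^N\to X$, $B_t\co X\to\ell_2^N$ and isometries $U_t,V_t\co\ell_2^{4k}\to\ell_2^N$ as follows. Let $P$ be the projection of Lemma~\ref{lem:proj} that fixes
\[
\sum_{s<t}\ran(A_sU_s)\qquad\text{and}\qquad\sum_{s<t}\ran(B_s'V_s).
\]
Its rank is at most $16k^2$, so~\eqref{eq:claim} fails for some $\tilde A,\tilde B$ with $[\tilde A]=[\tilde B]=1$. Put $A_t:=(I-P)\tilde A/K$ and $B_t:=\tilde B(I-P)/K$. Then $[A_t],[B_t]\le1$ and $\tnorm{B_tA_t}>2C_{50}+4$. By Lemma~\ref{lem:tail}, the $4k$ largest singular values of $B_tA_t$ add up to more than $C_{50}+4$. Using a singular value decomposition, choose $U_t,V_t$ such that $V_t^\top B_tA_tU_t$ is the diagonal matrix of these values. By the choice of $P$,
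\[
B_tA_sU_s=0\qquad\text{and}\qquad V_s^\top B_sA_t=0\qquad\text{for } s<t.
\]

Let $A$ consist of all $kN$ columns of the $A_t$, and $B$ of all rows of the $B_t$, so that $[A][B]\le k$. Let $U$ and $V$ be the block diagonal isometries with blocks $U_t$ and $V_t$. Then $T:=V^\top BAU$ is diagonal with entries in $[0,1]$, and $\sigma_j(T)\le\sigma_j(BA)$. As $kN=k^{50}$, Lemma~\ref{lem:tail} gives
\[
k\,(C_{50}+4)\;<\;\tr T\;\le\;4k+\sum_{j\ge4k}\sigma_j(BA)\;\le\;4k+C_{50}\,k .
\]
This contradiction proves the claim.

Now take $P$ as in~\eqref{eq:claim} and $G_n:=\ran P'$. Let $E\subseteq\ker P$ have dimension $m\le n^3$. By the Hahn--Banach theorem,
\begin{equation}\label{eq:onE}
\tnorm{BA}\;\le\;\kappa\,[A]\,[B]
\end{equation}
for all $A\co\ell_2^N\to E$ and $B\co E\to\ell_2^N$. The restriction to $N$ vectors can be dropped. Indeed, identify $E$ with $\R^m$ as a vector space. The nonzero singular values of $BA$ depend only on $AA^\top$ and $B^\top B$. If $[A]=1$, then $AA^\top$ is a convex combination of matrices $xx^\top$ with $\norm{x}=1$. By Carath\'eodory's theorem, $m^2+1\le N$ of them suffice. The same applies to $B$, and so~\eqref{eq:onE} holds for any number of vectors. Consequently,
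\[
[AU]\,=\,\sup_{[B]\le1}\tr(BAU)\,\le\,\kappa\,[A]
\]
for every orthogonal $U$, and the criterion yields $d(E)\le\kappa$.
\end{proof}

It remains to put the different scales together. From now on, let
\[
s_j\,:=\,2^{2^j},\qquad\text{so that}\qquad s_{j+1}=s_j^2 .
\]
Put $P_j:=0$ for $j\le2$. For $j\ge3$, let $P_j$ be the projection of Lemma~\ref{lem:proj} that fixes $\ran P_{j-1}$ and $\ran P_{j-1}'+G_{s_j}$. Then $P_iP_j=P_{\min\{i,j\}}$ and $\norm{I-P_j}\le K$. The ranks satisfy $r_j\le4r_{j-1}+2s_j$, and hence $r_j\le4s_j\le\min\{s_{j+1},s_{j-1}^3\}$ for $j\ge3$.

For $j\ge3$, Proposition~\ref{prop:poly} applies to all subspaces of $\ker P_j$ of dimension at most $s_j^3$. In particular, $d(\ran(P_j-P_{j-1}))\le\kappa$ for $j\ge4$. By John's theorem and $\kappa\ge32$, this also holds for $j\le3$.

Given $2\le k\le n$, let
\[
p:=\lfloor\log\log k\rfloor-1,\qquad q:=\lceil\log\log n\rceil+3,\qquad Y:=\ker P_p.
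\]
The space $Y$ does not depend on $n$ and has codimension at most $s_{p+1}\le k$. For $k=2$, we have $Y=X$. On $Y$, the identity is the sum of the $m:=q-p+1\le7\Lambda(n,k)$ projections
\[
\Pi_j:=P_j-P_{j-1}\quad(p<j\le q)\qquad\text{and}\qquad\Pi_{q+1}:=I-P_q,
\]
each of norm at most $2K$. Let $E\subseteq Y$ with $\dim E\le n$. Since $n\le s_q$, each of the spaces $\Pi_j(E)$ carries a Euclidean norm with $\norm{y}\le|y|_j\le\kappa\norm{y}$. The Euclidean norm $|x|:=(\sum_j|\Pi_jx|_j^2)^{1/2}$ on $E$ then satisfies $|x|\le2K\kappa\sqrt m\,\norm{x}$.

Call $y_1,\dots,y_m\in X$ \emph{$K$-basic} if $\norm{\sum_{i\ge l}c_iy_i}\le K\norm{\sum_ic_iy_i}$ for all $l$ and all scalars $c_i$, where zero vectors are allowed. Let $u(m)$ be the best constant in
\[
\Bigl\|\sum_{i=1}^my_i\Bigr\|\;\le\;u(m)\,\Bigl(\sum_{i=1}^m\norm{y_i}^2\Bigr)^{1/2}
\]
for such sequences. The vectors $\Pi_jx$ are $K$-basic because $\norm{I-P_j}\le K$. So $\norm{x}\le u(m)|x|$, and
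\begin{equation}\label{eq:Du}
D_n(Y)\;\le\;2K\kappa\,\sqrt m\;u(m).
\end{equation}
The trivial bound $u(m)\le\sqrt m$ already gives, for $k=2$,
\begin{equation}\label{eq:loglog}
D_n(X)\;\le\;14K\kappa\,(1+\log\log n).
\end{equation}

To lower the exponent, we use the classical argument for basic sequences in superreflexive spaces, cf.~\cite{Jam}. Subsequences and consecutive block sums of a $K$-basic sequence are $K$-basic. Hence $u$ is nondecreasing and $u(mm')\le u(m)u(m')$. In a Hilbert space, the cosine of the angle between two nonzero $K_1$-basic vectors is at most $(1-K_1^{-2})^{1/2}$ in modulus, so that
\[
|y_1+y_2|^2\;\le\;2\,\bigl(1-(2K_1)^{-2}\bigr)\bigl(|y_1|^2+|y_2|^2\bigr).
\]
By~\eqref{eq:loglog}, the span of $2^l$ vectors of $X$ has distance at most $\delta_l:=14K\kappa(1+\log l)$ to Euclidean space. Using the last inequality in $l$ rounds with $K_1=K\delta_l$, we obtain
\[
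u(2^l)^2\;\le\;2^l\,\delta_l^2\,\bigl(1-(2K\delta_l)^{-2}\bigr)^l .
\]
As $\delta_l$ grows only logarithmically, there is $l\ge2$, depending only on $\Gamma$, with $u(2^l)^2\le2^{l-1}$. Submultiplicativity gives $u(m)^2\le2^l\,m^{1-1/l}$ for all $m$. Inserting this into~\eqref{eq:Du} proves Theorem~\ref{thm:main} with $\alpha=1-\frac1{2l}$. \qed

\section{Weak Hilbert spaces with large distances}\label{sec:example}

We now show that Theorem~\ref{thm:main} has the right order. By~\cite{NT}, this is impossible for spaces with an unconditional basis. Our construction combines Babenko's conditional basis of Hilbert space~\cite{Bab} with large systems of almost orthogonal vectors. These vectors are used subject to a counting condition in the spirit of the Schreier and Tsirelson spaces.

\begin{theorem}\label{thm:example}
For every $\alpha\in(0,1)$, there are a separable weak Hilbert space $X$ and $c>0$ such that
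\[
D_{n,k}(X)\;\ge\;c\,\Lambda(n,k)^\alpha
\qquad\text{for all } 2\le k\le n.
\]
In particular, $D_n(X)\ge c\,(1+\log\log n)^\alpha$ for all $n\ge2$.
\end{theorem}

Fix $\alpha\in(0,1)$. Let $W$ be the Hilbert space obtained by completing the finitely supported real sequences under
\[
|v|_W^2\,:=\,\frac{1-\alpha}{2\pi}\int_{-\pi}^{\pi}\Bigl|\sum_jv_je^{\mathrm{i}j\xi}\Bigr|^2\,\Bigl|\frac{\xi}{\pi}\Bigr|^{-\alpha}\,d\xi .
\]
The unit vectors satisfy $|e_j|_W=1$. There is $\beta\ge1$, depending only on $\alpha$, such that
\begin{equation}\label{eq:W}
\Bigl|\sum_{j\ge p}v_je_j\Bigr|_W\le\beta\,|v|_W
\qquad\text{and}\qquad
\Bigl|\sum_{j=p}^{p+m-1}v_j\Bigr|\le\beta\,m^{(1-\alpha)/2}\,|v|_W
\end{equation}
for all $p,m$ and all finitely supported $v$. The first inequality is, after a shift of the indices, the theorem that the Riesz projection is bounded on $L_2((-\pi,\pi),|\xi|^{-\alpha}d\xi)$, see~\cite{Bab}. For the second, write the sum as an integral against a Dirichlet kernel, which is bounded in modulus by $\min\{m,\pi/|\xi|\}$. Then apply the Cauchy--Schwarz inequality and
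\[
\int_{-\pi}^\pi\min\{m,\pi/|\xi|\}^2\,|\xi|^\alpha\,d\xi\;=\;O(m^{1-\alpha}).
\]

Let $H_j$ be the Euclidean space of dimension $s_j^5$, with norm $|\cdot|$, and put $M_j:=s_{2j}^{11}$. We call $j$ the \emph{level}.

\begin{lemma}\label{lem:vectors}
There are $j_0\ge1$ and unit vectors $u_j^+(\theta),u_j^-(\theta)\in H_j$, for $j\ge j_0$ and $\theta=1,\dots,M_j$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Any two of the $2M_j$ vectors of level $j$ have inner product at most $s_j^{-2}$ in modulus.
\item For both signs, all $p\ge j_0$ and all $x_j\in H_j$,
\[
\frac1{M_p}\sum_{\theta=1}^{M_p}\Bigl(\sum_{j=p}^{2p}\ipr{x_j,u_j^\pm(\theta)}\Bigr)^2\;\ge\;\frac12\sum_{j=p}^{2p}\frac{|x_j|^2}{s_j^5}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose all coordinates of all vectors independently and uniformly from $\{\pm s_j^{-5/2}\}$. By Hoeffding's inequality, the mean of $n$ independent random signs exceeds $\delta$ in modulus with probability at most $2e^{-n\delta^2/2}$. So (a) fails at level $j$ with probability at most $4M_j^2e^{-s_j/2}$.

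The signs that occur in (b) form a matrix with $M_p$ rows and at most $2s_{2p}^5$ columns. If the inner products of distinct columns, divided by $M_p$, are at most $s_{2p}^{-5}/4$ in modulus, then (b) holds by Gershgorin's theorem. So (b) fails for a given $p$ with probability at most $8s_{2p}^{10}e^{-s_{2p}/32}$. Since $\log M_j=11\cdot4^j$, both series of probabilities converge, and we take $j_0$ so large that their tails add up to less than~$1$.
\end{proof}

We put $u_j^\pm(\theta):=0$ for $\theta>M_j$. Let $H$ be the algebraic orthogonal sum of the $H_j$, $j\ge j_0$. We write $x_j$ for the component of $x\in H$ in $H_j$, and $T_px:=\sum_{j\ge p}x_j$. By (a), a Gram matrix of at most $s_j^2$ vectors of level $j$ has norm at most $2$. That is,
\begin{equation}\label{eq:bessel}
\sum_{\theta\in\Theta}\ipr{x,u_j^\pm(\theta)}^2\;\le\;2\,|x_j|^2
\qquad\text{if } |\Theta|\le s_j^2 .
\end{equation}

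A \emph{schedule} is a map $t\co\N\to\{j_0,j_0+1,\dots\}\cup\{\infty\}$ such that
\[
\#\{\theta\co t(\theta)\le j\}\;\le\;s_j\qquad\text{for all } j\ge j_0 .
\]
It specifies the level from which on the label $\theta$ is used. Each schedule defines two \emph{Hilbertian} seminorms on $H$, that is, seminorms induced by positive semidefinite bilinear forms, namely
\[
\varphi_t^\pm(x)\,:=\,\Bigl(\sum_{\theta\in\N}\Bigl|\sum_{j\ge t(\theta)}\ipr{x,u_j^\pm(\theta)}\,e_j\Bigr|_W^2\Bigr)^{1/2}.
\]
By~\eqref{eq:bessel}, we have $\varphi_t^\pm(x)\le\sqrt2\,|x|$ for $x\in H_j$. We can therefore define three norms on $H$ by
\begin{align*}
\norm{f}_{*}&\,:=\,\max\bigl\{|f|,\ \sup\nolimits_t\varphi_t^-(f)\bigr\},\\
\norm{x}_{\circ}&\,:=\,\sup\bigl\{\ipr{x,f}\co f\in H,\ \norm{f}_*\le1\bigr\},\\
\norm{x}&\,:=\,\max\bigl\{\norm{x}_\circ,\ \sup\nolimits_t\varphi_t^+(x)\bigr\}.
\end{align*}
Let $X$ be the completion of $(H,\norm{\cdot})$. The vectors $u_j^-(\theta)$ will produce unusually short elements of $X$, and the $u_j^+(\theta)$ unusually short functionals.

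By~\eqref{eq:W}, each $T_p$ has norm at most $\beta$ for all $\varphi_t^\pm$. As $T_p$ is an orthogonal projection, the same bound follows for all three norms. Moreover,
\begin{equation}\label{eq:level}
2^{-1/2}\,|x|\;\le\;\norm{x}\;\le\;2^{1/2}\,|x|\qquad\text{for } x\in H_j .
\end{equation}
Finally, the two systems of vectors hardly interact. Suppose that $f\in H$ has components $f_j=\sum_\theta c_{j\theta}\,u_j^\pm(\theta)$, with one fixed sign and $\sum_\theta|c_{j\theta}|\le s_j$. Then $|\ipr{f,u_j^\mp(\theta)}|\le s_j^{-1}$ by (a), and hence, for every schedule $t$,
\begin{equation}\label{eq:cross}
\varphi_t^\mp(f)\;\le\;\sum_j\varphi_t^\mp(f_j)\;\le\;\sum_{j\ge1}s_j^{-1/2}\;\le\;1 .
\end{equation}

The next lemma says that many schedules can be merged into one, at the price of a delay by one level.

\begin{lemma}\label{lem:merge}
Let $p\ge j_0$, and let $t_1,\dots,t_N$ be schedules, where $N\le s_p$. There are Hilbertian seminorms $\psi^+,\psi^-$ on $H$ with
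\[
\psi^-(x)\le3\beta\,\norm{x}_*\qquad\text{and}\qquad\psi^+(x)\le3\beta\,\norm{x}
\qquad\text{for } x\in H,
\]
such that $|x|\le\psi^-(x)$ and $\varphi_{t_i}^\pm(x)\le\psi^\pm(x)$ for all $i$ and all $x\in T_p(H)$.
\end{lemma}

\begin{proof}
Let $\tau:=\max\{p,\min_it_i\}$. The number of $\theta$ with $\tau(\theta)\le j$ is zero for $j<p$, and at most $Ns_j\le s_j^2=s_{j+1}$ for $j\ge p$. Hence $t:=\tau+1$ is a schedule. The terms lost by this delay are measured by
\[
\chi^\pm(x)\,:=\,\Bigl(\sum_{\theta\co\tau(\theta)<\infty}\ipr{x,u^\pm_{\tau(\theta)}(\theta)}^2\Bigr)^{1/2}.
\]
For $x\in T_p(H)$, the sequence that belongs to $\theta$ in $\varphi_{t_i}^\pm(x)$ is a tail of the sequence $\sum_{j\ge\tau(\theta)}\ipr{x,u_j^\pm(\theta)}e_j$. Splitting off the first term of the latter and using~\eqref{eq:W}, we get
\begin{equation}\label{eq:delay}
\varphi_{t_i}^\pm(x)\;\le\;\beta\,\bigl(\varphi_t^\pm(x)+\chi^\pm(x)\bigr).
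\end{equation}

By~\eqref{eq:bessel}, we have $\chi^\pm(x)\le\sqrt2\,|x|$ on $H$. For $\chi^+$ we need more. It is the supremum of $\ipr{x,f}$ over the finite sums $f=\sum_\theta c_\theta u^+_{\tau(\theta)}(\theta)$ with $\sum_\theta c_\theta^2\le1$. These satisfy $|f|\le\sqrt2$. At most $s_j^2$ coefficients belong to level $j$, so~\eqref{eq:cross} applies as well. Thus $\norm{f}_*\le\sqrt2$, and $\chi^+(x)\le\sqrt2\,\norm{x}_\circ\le\sqrt2\,\norm{x}$.

In view of~\eqref{eq:delay} and $\sqrt6\le3$, the seminorms
\begin{align*}
\psi^-(x)&:=\sqrt3\,\beta\,\bigl(\varphi_t^-(x)^2+|x|^2\bigr)^{1/2},\\
\psi^+(x)&:=\sqrt2\,\beta\,\bigl(\varphi_t^+(x)^2+\chi^+(x)^2\bigr)^{1/2}
\end{align*}
have all the required properties.
\end{proof}

\begin{lemma}\label{lem:weak}
We have $\Gamma(X)\le115\,\beta^2$.
\end{lemma}

\begin{proof}
We use two observations on an $N\times N$ matrix $(\ipr{y_l,b_i})$. First, if $\psi$ is a Hilbertian seminorm on the span of the $y_l$ with $|\ipr{\cdot,b_i}|\le\psi$ there and $\psi(y_l)\le c$, then the trace norm is at most $cN$. Indeed, the matrix is then a product of two matrices with Hilbert--Schmidt norms at most $\sqrt N$ and $c\sqrt N$. Second, the trace norm is convex and continuous in each row. By the bipolar theorem, a bound for all $b_i$ from a symmetric norming set therefore extends to the dual unit ball.

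Let $p\ge j_0$ be minimal with $N\le s_p$. For each of the three norms, we estimate the trace norm of the $N\times N$ matrix $(\ipr{T_py_l,b_i})$, where $y_l\in H$ and $b_i$ lie in the unit ball and the dual unit ball, respectively.

For $\norm{\cdot}_*$, we may assume that each $b_i$ is dominated by $|\cdot|$ or by some $\varphi_{t_i}^-$. On $T_p(H)$, all of them are dominated by the seminorm $\psi^-$ of Lemma~\ref{lem:merge}, and $\psi^-(T_py_l)\le3\beta^2$. So the trace norm is at most $3\beta^2N$.

For $\norm{\cdot}_\circ$, we may assume that $b_i\in H$ and $\norm{b_i}_*\le1$. Each $y_l$ is a functional of norm at most one on $(H,\norm{\cdot}_*)$, and $\ipr{T_py_l,b_i}=\ipr{y_l,T_pb_i}$. By transposition, the bound $3\beta^2N$ holds again.

For $\norm{\cdot}$, we may assume that each $b_i$ is dominated by $\norm{\cdot}_\circ$ or by some $\varphi_{t_i}^+$. The rows of the first kind contribute at most $3\beta^2N$ by the previous case. The others contribute at most $3\beta^2N$ by Lemma~\ref{lem:merge}, now with $\psi^+$. So the trace norm is at most $6\beta^2N$.

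Now let $G=(\ipr{y_l,b_i})$ with $y_l\in H\cap B_X$ and $b_i\in B_{X'}$, and split the $y_l$ according to levels. The projection $T_j-T_{j+1}$ has norm at most $2\beta$. By~\eqref{eq:level} and the first observation, a single level contributes a matrix of trace norm at most $4\beta N$. So the levels $j\ge p-4$ together contribute a matrix $G_1$ with $\tnorm{G_1}\le22\beta^2N$. If there are further levels, then $s_{p-1}<N$, and their total dimension is at most $2s_{p-5}^5=2s_{p-1}^{5/16}\le2\sqrt N$. Hence $G-G_1$ has rank at most $2\sqrt N$. As $\norm{G}\le N$, the AM--GM inequality gives
\[
|\det G|\;\le\;N^{2\sqrt N}\prod_{i<N}\bigl(1+\sigma_i(G_1)\bigr)\;\le\;N^{2\sqrt N}\,(23\beta^2)^N .
\]
It remains to note that $N^{2/\sqrt N}\le e^{4/e}<5$ and that $H$ is dense in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
By Lemma~\ref{lem:weak}, $X$ is a weak Hilbert space. Let $K:=3\,\Gamma(X)^2$. Take $j_0\le p\le q\le2p$, and put
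\[
E:=H_p\oplus\dots\oplus H_q,\qquad m:=q-p+1,\qquad\lambda:=\beta\,m^{(1-\alpha)/2}.
\]
We first show that every subspace $F\subseteq E$ of codimension at most $k\le s_p$ satisfies
\begin{equation}\label{eq:lower}
d(F)\;\ge\;\frac{m^\alpha}{4K\beta^2}.
\end{equation}

For $\theta\le M:=M_p$, let $z_\theta^\pm:=\sum_{j=p}^qu_j^\pm(\theta)\in E$. Consider the schedule $t$ that has the value $p$ at $\theta$ and $\infty$ elsewhere. The second inequality in~\eqref{eq:W} gives $|\ipr{x,z_\theta^\pm}|\le\lambda\,\varphi_t^\pm(x)$ for all $x\in H$. For the sign $+$, this shows that $z_\theta^+$ is a functional of norm at most $\lambda$ on $X$. For the sign $-$, it shows $\norm{z_\theta^-}_\circ\le\lambda$, and then $\norm{z_\theta^-}\le\lambda$ by~\eqref{eq:cross}.

Let $A\co\ell_2^M\to E$ have the columns $z_\theta^-/\sqrt M$, and let $B\co E\to\ell_2^M$ have the rows $z_\theta^+/\sqrt M$. Then $[A],[B]\le\lambda$. Let $\Sigma$ be the operator on $E$ that multiplies $H_j$ by $s_j^{-5}$, so that $\tr\Sigma=m$. With respect to the Euclidean structure of $E$, Lemma~\ref{lem:vectors}(b) says that $AA^\top\ge\frac12\Sigma$ and $B^\top B\ge\frac12\Sigma$. So there are Euclidean contractions $U,V$ with $\Sigma^{1/2}=\sqrt2\,AU=\sqrt2\,VB$. Then $\Sigma=2\,VBAU$, and
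\[
\sum_{i\ge2k}\sigma_i(BA)\;\ge\;\frac12\sum_{i\ge2k}\sigma_i(\Sigma)\;\ge\;\frac12\Bigl(m-\frac{2k}{s_p^5}\Bigr)\;\ge\;\frac m4 .
\]
Now apply Lemma~\ref{lem:proj} in the space $E$, to the zero subspace and the annihilator of $F$. We obtain a projection $P$ of rank at most $2k$ with $\ran(I-P)\subseteq F$ and $\norm{I-P}\le K$. By~\eqref{eq:easy},
\[
\frac m4\;\le\;\tnorm{B(I-P)A}\;\le\;d(F)\,K\lambda^2,
\]
which is~\eqref{eq:lower}.

Given $2\le k\le n$, we choose
\[
p:=j_0+\Bigl\lceil\frac{\log\log n+\log\log k}{2}\Bigr\rceil
\qquad\text{and}\qquad
q:=\lfloor\log\log n\rfloor-3 .
\]
Then $k\le s_p$, $q\le2p$ and $m\ge\frac12\Lambda(n,k)-j_0-5$. If $\Lambda(n,k)\ge4(j_0+5)$, then $m\ge\frac14\Lambda(n,k)$ and $\dim E\le2s_q^5\le s_{q+3}\le n$, so~\eqref{eq:lower} gives the claim. In the remaining case, it follows from $D_{n,k}(X)\ge1$ by decreasing~$c$. The last assertion is the case $k=2$.
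\end{proof}

\medskip

We can now answer the questions of Johnson and Naor.

\begin{corollary}\label{cor:JN}
Let $h\co\N\to[1,\infty)$. Every weak Hilbert space is $h$-Hilbertian if and only if
\[
\liminf_{n\to\infty}\frac{\log h(n)}{\log n}\;>\;0 .
\]
Moreover, the weak Hilbert spaces of Theorem~\ref{thm:example} do not satisfy the Johnson--Lindenstrauss lemma.
\end{corollary}

\begin{proof}
If the lower limit is positive, then $n^\eps=O(h(n))$ for some $\eps\in(0,1)$, and we apply Theorem~\ref{thm:main} with $k=\lceil n^\eps\rceil$. Suppose that it is zero, and let $X$ be as in Theorem~\ref{thm:example}. For every $C\ge2$ and $k:=\lceil Ch(n)\rceil$, there is a subsequence along which $k\le n$ and $\Lambda(n,k)\to\infty$. So $D_{n,k}(X)$ is unbounded, and $X$ is not $h$-Hilbertian.

By~\cite[Theorem~1.1]{JN}, every space that satisfies the Johnson--Lindenstrauss lemma has $D_n(X)\le2^{2^{O(\log^*n)}}$, where $\log^*n$ is the number of logarithms needed to bring $n$ down to at most $1$. This bound is $o((\log\log n)^\alpha)$, which is incompatible with Theorem~\ref{thm:example}.
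\end{proof}

\begin{remark}[Sharpness and the exponent]
Theorem~\ref{thm:main} forces $\Gamma(X)$ to tend to infinity as $\alpha\to1$ in Theorem~\ref{thm:example}. In the construction, this happens through the constant $\beta$ in~\eqref{eq:W}. We have not determined the best exponent for a prescribed value of $\Gamma(X)$.
\end{remark}

\end{document}
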